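\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\pk}{\operatorname{pk}}
\newcommand{\Ghyp}{G_{\mathrm{hyp}}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Prescribing distortion in hydra groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one of Dison and Riley's hydra groups, the $\textup{CAT}(0)$, biautomatic, free--by--cyclic, one--relator group $\langle a,t \mid [a,t,t,t]\rangle$, has free subgroups of bounded rank whose distortion functions run through all of Ackermann's functions. More generally, we determine exactly which functions $f$ with $2^{f(n)}\le f(Cn+C)$ are distortion functions in this group: they are the time functions of Turing machines. The same holds in every free--by--cyclic group whose monodromy grows polynomially with degree at least two, and in an explicit hyperbolic, one--relator, free--by--cyclic group. The distortion comes from walks around labyrinths, encoded as Collatz--like permutations.

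\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 20F65, 20F10, 20F67.

\noindent\emph{Key words and phrases:} free--by--cyclic group, subgroup distortion, Dehn function, hydra, Collatz--like permutation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Theseus in the labyrinth}

Theseus needed Ariadne's thread to get through the labyrinth. Had its passages formed a tree, he could have managed by keeping one hand on the wall. That rule takes him to every room and can be run backwards, but it may send him on an enormous detour between two rooms that are almost side by side. Such detours produce the distortion in this article.

Our rooms are the integers, and the rule for moving is a \emph{Collatz--like permutation}. This is a bijection $\pi:\Z\to\Z$ such that $\Z$ is a disjoint union of finitely many progressions $m_j+\alpha_j\Z$ on which
\begin{equation}\label{collatz}
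\pi(m_j+\alpha_j i)\ =\ m'_j+\beta_j i \qquad (i\in\Z),
\end{equation}
where $\alpha_j$ and $\beta_j$ are positive integers. Collatz's own example is $2i\mapsto 3i$, $4i+1\mapsto 3i+1$, $4i+3\mapsto 3i+2$, under which
$$8\ \to\ 12\ \to\ 18\ \to\ 27\ \to\ 20\ \to\ 30\ \to\ 45\ \to\ 34\ \to\ \cdots .$$
A \emph{walk} is a sequence $(a_i)_{i\in\Z}$ of distinct integers with $a_{i+1}=\pi(a_i)$. We measure its detours by the \emph{peak}
$$\pk(i)\ :=\ \max\{\,|a_j| \ :\ j \text{ lies between $0$ and $i$ inclusive}\,\}.$$

Peaks can be prescribed with great freedom. Call a sequence $g_0,g_1,\ldots$ of partial functions $\N\to\N$ a \emph{linear--space family} when a deterministic Turing machine can decide whether $g_e(w)=v$ in space linear in the binary lengths of $e$, $w$ and $v$. As $v$ is part of the input, the $g_e$ may grow extremely fast. Define
$$g_e^*(n)\ :=\ \max\big(\{n\}\cup\{\,g_e(w) : w\le n \text{ and $g_e(w)$ is defined}\,\}\big).$$
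All our logarithms are to base $2$, and $\exp^{(k)}$ is the $k$--fold iterate of $n\mapsto 2^n$.

\begin{prop}\label{labyrinth}
For every linear--space family there is a Collatz--like permutation $\pi$, with $\beta_j\ge 2\alpha_j$ for some $j$, that has the following property. For each $e$ there are disjoint walks $(a_i)$, $(b_i)$, $(c_i)$ and a constant $C$ such that
\begin{enumerate}
\item both $\log(|b_i|+2)$ and $|c_i|+2$ lie between $(|i|+1)/C$ and $C(|i|+1)$;
\item whenever $g_e(w)$ is defined, there is an $i$ with $|a_i-b_w|\le C$ and $\pk(i)\ge 2^{w+g_e(w)}$;
\item if $|a_i|\le 2^n$, then $\pk(i)\le 2^{Cg_e^*(n)+C}$.
\end{enumerate}
\end{prop}

Here $\pk$ refers to $(a_i)$. The other two walks will provide short cuts to the rooms in (ii).

\subsection{Prescribed subgroup distortion}

For finitely generated groups $H\le G$ with word lengths $|\cdot|_H$ and $|\cdot|_G$, the distortion function is
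$$\Dist^G_H(n)\ :=\ \max\{\,|h|_H \ :\ h\in H,\ |h|_G\le n\,\}.$$
We write $f\preceq f'$ when $f(n)\le Cf'(Cn+C)+Cn+C$ for some $C$ and all $n$, and $f\simeq f'$ when $f\preceq f'\preceq f$. Ackermann's functions are $A_1(n)=2n$ and $A_{k+1}(n)=A_k^{(n)}(1)$. A \emph{free--by--cyclic} group is a semidirect product $F\rtimes_\phi\Z$ with $F$ free of finite rank. It is \emph{polynomial of degree $d$} when $d\ge0$ is the least integer such that, for every $g\in F$, the cyclically reduced length of $\phi^n(g)$ is $O(n^d)$.

Dison and Riley \cite{DR} proved that the hydra group
$$G_k\ =\ \langle\, a,t \ \mid\ [a,\underbrace{t,\ldots,t}_k]=1\,\rangle$$
has a free subgroup of rank $k$ with distortion $\simeq A_k$, although $G_k$ is free--by--cyclic, one--relator, $\textup{CAT}(0)$ and biautomatic, and has the rapid decay property. The group $G_k$ is polynomial of degree $k-1$. So each step up Ackermann's hierarchy costs them one in the degree and one in the rank. Neither cost is necessary.

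\begin{thm}\label{ackermann}
Let $G$ be any free--by--cyclic group that is polynomial of degree at least two, for instance $G_3$. There is an integer $r$ such that, for every $k\ge1$, the group $G$ has a free subgroup of rank at most $r$ with distortion $\simeq A_k$.
\end{thm}

The condition on the degree is sharp. Nguyen \cite[Theorem~1.3 and \S1.4]{Nguyen} has shown that in degree one every finitely generated subgroup has distortion $\simeq n$, $n^2$ or $2^n$. In degree zero all are undistorted \cite[Lemma~8.6]{Linton}. Nguyen leaves open what happens in degree two and above.

Ackermann's functions turn out to play no special role. Call a non--decreasing $f:\N\to\N$ \emph{steep} when
$$2^{f(n)}\ \le\ f(Cn+C)$$
for some $C$ and all $n$. Examples are $\exp^{(\lfloor\log (n+1)\rfloor)}(1)$ and the $A_k$ with $k\ge3$. The \emph{time function} of a deterministic Turing machine assigns to $n$ its longest running time on an input of length at most $n$ on which it halts (or $0$ if there is none). The machine need not halt on every input. \emph{Elementary time} means time at most $\exp^{(k)}(n)$ for some $k$.

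Our main theorem identifies all the steep distortion functions. It also applies to
\begin{equation}\label{hyperbolic}
\Ghyp\ :=\ \langle\, x,y,\sigma,\tau \ \mid\ U=V,\ \ \sigma^{-1}x\sigma=y,\ \ \tau^{-1}x\tau=\sigma\,\rangle,
\end{equation}
where $U=xy\,x^2y^2\cdots x^9y^9$ and $V=yx\,y^2x^2\cdots y^9x^9$. We will see that $\Ghyp$ is hyperbolic and has all five of the properties listed above for $G_k$. (With $U=xy$ and $V=yx$ instead, \eqref{hyperbolic} is one of the presentations of $G_3$ in \cite{DR}.)

\begin{thm}\label{main}
Let $G$ be a free--by--cyclic group that is polynomial of degree at least two, or let $G=\Ghyp$. There is an integer $r$ such that, for every steep function $f$, the following are equivalent.
\begin{enumerate}
\item $f\simeq\Dist^G_H$ for some free subgroup $H\le G$ of rank at most $r$.
\item $f$ is $\simeq$--equivalent to the distortion of a finitely generated subgroup of some finitely generated group whose word problem is solvable in elementary time.
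\item $f$ is $\simeq$--equivalent to the Dehn function of a finitely presented group.
\item $f$ is $\simeq$--equivalent to the time function of a Turing machine.
\end{enumerate}
\end{thm}

So any steep distortion that occurs in an automatic, $\textup{CAT}(0)$ or free--by--cyclic group already occurs for a free subgroup of $G_3$. The theorem applies to $f(n)=A_n(n)$. This gives a positive answer to the question in \cite{DR} of whether a finite--rank free subgroup of a one--relator group can have distortion $\succeq A_k$ for all $k$. It also applies to the time function of a universal machine, and so each of these groups $G$ has a free subgroup with unsolvable membership problem.

In the polynomial case we can also prescribe distortion all the way down to $2^n$.

\begin{thm}\label{low}
Let $G$ be a free--by--cyclic group that is polynomial of degree at least two. Suppose $g:\N\to\N$ is non--decreasing, its graph is decidable in linear space, and $g(n)\ge n$ and $2g(n)\le g(Cn+C)$ for some $C$ and all $n$. Then $G$ has a finite--rank free subgroup with distortion $\simeq 2^{g(n)}$.
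\end{thm}

For example, $G_3$ has free subgroups with distortion $2^{n^\alpha}$ for every rational $\alpha\ge1$, with distortion $n!$, and with distortion $\exp^{(k)}(n)$ for every $k\ge1$.

Here is how these results compare with earlier work. Brady, Dison and Riley \cite{BDR} found, for each $k$, a hyperbolic free--by--cyclic group with a free subgroup of rank $k+18$ and distortion $\succeq A_k$, without a matching upper bound. Dani and Riley realised $\exp^{(k)}(n^{p/q})$ by free subgroups of hyperbolic groups \cite{DaR1}, and $2^{T(n)^3}$, for a wide class of time functions $T$, by normal subgroups of hyperbolic groups \cite{DaR2}. In these constructions the ambient group is built to suit the function. The closest precedent for a fixed ambient group is the theorem of Ol'shanskii and Sapir \cite{OS} that the distortion functions in $F_2\times F_2$ are the Dehn functions. The highly distorted subgroups there are not finitely presentable. Sapir, Birget and Rips \cite{SBR} relate Dehn functions to time functions much more finely than our equivalence of (iii) and (iv); the new content of Theorem~\ref{main} is the equivalence with (i).

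We fall short of listing every distortion function in $G$. For functions that are not steep we have the sufficient condition of Theorem~\ref{low}, and a classification only up to a coarser equivalence (Proposition~\ref{coarse}). We do not determine the least $r$, or which free--by--cyclic groups with exponentially growing monodromy satisfy Theorem~\ref{main}.

\subsection{Prescribed Dehn functions}

In \cite{DR}, adjoining to $G_k$ a letter that commutes with the distorted subgroup gives a group with Dehn function $\simeq A_k$. The same device now yields all steep Dehn functions from a fixed base group.

\begin{cor}\label{dehn}
There is an integer $r$ such that every steep Dehn function, and in particular every $A_k$ with $k\ge3$, is $\simeq$--equivalent to the Dehn function of
$$\langle\, a,t,p\ \mid\ [a,t,t,t]=1,\ \ [p,h_1]=\cdots=[p,h_r]=1\,\rangle$$
for some words $h_1,\ldots,h_r$ on $a^{\pm1}$ and $t^{\pm1}$.
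\end{cor}

\subsection{The organisation of the article}

Section~\ref{steep section} contains the one fact about steep functions that we need, and Section~\ref{labyrinth section} proves Proposition~\ref{labyrinth}. In Section~\ref{freeness section} we introduce groups we call \emph{arenas} and turn walks into free subgroups of them. We bound the distortion of these subgroups from below in Section~\ref{lower section} and from above in Section~\ref{upper section}. In Section~\ref{embedding section} we find an undistorted arena in each of our groups $G$. The theorems and the corollary are deduced in Section~\ref{final section}.

\subsection{Antecedents}

Simulating counter machines by Collatz--like maps through prime factorisations is due to Conway \cite{Conway}. Involutions that exchange residue classes were studied by Kohl \cite{Kohl}. Making a computation reversible by touring its tree of configurations is the method of Lange, McKenzie and Tapp \cite{LMT}. Kazachkov \cite{Kazachkov} has recently applied rules on arithmetic progressions to membership problems in right--angled Artin groups. The way our subgroups multiply integers by rationals is the dilation phenomenon of \cite{RW,HN,Nguyen}, which also drives the example $G_2$ of \cite{DR}. Lemma~\ref{polynomial arena} extends the embeddings of a right--angled Artin group in \cite{NW,Kudlinska}.

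\section{Steep functions}\label{steep section}

For non--decreasing $f,f':\N\to\N$, write $f\sqsubseteq f'$ when there is an integer $C$ with
$$f(n)\ \le\ \exp^{(C)}\big(f'(Cn+C)+Cn+C\big)$$
for all $n$, and write $f\approx f'$ when $f\sqsubseteq f'\sqsubseteq f$. This is an equivalence relation, and $f\simeq f'$ implies $f\approx f'$.

\begin{lemma}\label{steep}
If $f$ is steep and $f\approx f'$, then $f\simeq f'$.
\end{lemma}

\begin{proof}
Iterating the definition of steepness gives, for each $k$, a constant $D_k$ with
\begin{equation}\label{absorb}
\exp^{(k)}(f(n))\ \le\ f(D_kn+D_k).
\end{equation}
The $D_k$ can be taken to grow only exponentially in $k$, so $f(n)\ge n$ for all large $n$. Choose $C$ large enough to serve in both directions of $f\approx f'$ and to make $f(n)\geq n$ for $n\geq C$. Then $f'(n)\le\exp^{(C+1)}(f(Cn+C))$, so $f'\preceq f$ by \eqref{absorb}. With $n'=C(D_Cn+D_C)+C$, we also have
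$$\exp^{(C)}(f(n))\ \le\ f(D_Cn+D_C)\ \le\ \exp^{(C)}\big(f'(n')+n'\big),$$
and so $f\preceq f'$.
\end{proof}

\section{Building the labyrinth}\label{labyrinth section}

In this section we prove Proposition~\ref{labyrinth}.

A \emph{token machine} has finitely many states and has boxes $1,\ldots,d$ that hold tokens. Each state $q$ carries at most one instruction, of one of two kinds.
\begin{itemize}
\item[(a)] Put a new token in box $i$ and pass to state $q'$.
\item[(b)] If box $i$ is not empty, move a token from it to box $j$ and pass to state $q'$. Otherwise pass to state $q''$.
\end{itemize}
The machine halts in a state with no instruction. Taking $i=j$ in (b) gives a test, and taking $q'=q''$ as well gives an idle step. By inserting idle steps we arrange that $q'\ne q$ and $q''\neq q$ always.

A \emph{configuration} consists of a state and the contents of the boxes. Its \emph{size} is the total number of tokens, and its \emph{run} is the sequence of configurations that starts with it and follows the instructions. We call $c$ an \emph{ancestor} of $z$ when $z$ occurs in the run of $c$. Tokens are never destroyed, so the ancestors of $z$ are no larger than $z$, and there are only finitely many of them.

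By \cite{FMR}, there are a constant $B$ and a counter machine that decides whether $g_e(w)=v$ while the sum of its counters stays at most $B(w+e+v+1)$. (One cuts the Turing machine's tape into a bounded number of blocks, each short enough to be coded by a number of this size.) We may assume that it starts and finishes with $w$, $e$, $v$ in its first three counters, and that it starts with the others at zero.

Our token machine keeps $w$, $e$, $v$ in boxes $1$, $2$, $3$. Box $4$ is the \emph{store}, and the remaining boxes hold the other counters. It works in \emph{rounds}, as follows.
\begin{itemize}
\item[1.] Empty boxes $5,\ldots,d$ into the store.
\item[2.] Run the counter machine. Take the token for each increment from the store, halting if the store is empty. Return the token from each decrement to the store.
\item[3.] If the answer is no, put one new token in box $3$ and $B$ new tokens in the store, and begin another round. If it is yes, empty all boxes other than $2$ and $4$ into the store and enter the \emph{final loop}. This alternates for ever between an idle step and putting a new token in the store.
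\end{itemize}

Fix $e$. The \emph{spine} is the set of configurations in the final loop that have $e$ tokens in box $2$ and none outside boxes $2$ and $4$. It is the run of a single configuration $z_0$. Let $\T$ be the graph whose vertices are the configurations whose runs meet the spine, each joined to its successor. Any two of these runs merge. None repeats a configuration, since size is unbounded along the spine. So $\T$ is a tree, and it contains all ancestors of its vertices. It is our labyrinth.

Let $I_w$ be the configuration at the start of a round in which boxes $1,2,3,4$ hold $w$, $e$, $0$, $B(w+e+1)$ tokens and the others are empty.

\begin{lemma}\label{tree}
\mbox{}
\begin{enumerate}
\item If $g_e(w)$ is defined, then $I_w\in\T$, and the geodesic from $I_w$ to $z_0$ passes through a configuration of size at least $w+g_e(w)$.
\item Every $c\in\T$ of size at most $n$ is an ancestor of a configuration on the spine of size at most $n+(B+1)(g_e^*(n)+1)$.
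\end{enumerate}
\end{lemma}

\begin{proof}
In the run of $I_w$ the store holds $B(w+e+v+1)$ tokens whenever Step~2 begins, so the machine does not halt. It tries $v=0,1,\ldots,g_e(w)$ in turn, and only then joins the spine. This proves (i).

For (ii), note that $c$ may be in the middle of a round, with meaningless contents in its boxes. Let $z$ be the first configuration of its run that is in the final loop. That loop alters only the store, so $z$ is on the spine. If the run begins no round before $z$, then it creates no tokens before $z$. Otherwise, when it first begins a round, its size is at most $n+B+1$ and box $1$ holds some $w\le n$. From then on Step~2 answers correctly and restores boxes $1$, $2$ and $3$. In particular box $2$ holds $e$, since it does at $z$. As the answer is eventually yes, $g_e(w)$ is defined and at most $g_e(w)$ further answers are no. Each of these creates $B+1$ tokens.
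\end{proof}

\begin{proof}[Proof of Proposition~\ref{labyrinth}]
Let $Q_0$ be the set of states and let $p_1=2,p_2=3,\ldots$ be the primes. Identify the configuration that has state $q$ and $n_i$ tokens in box $i$ with $(q,\prod p_i^{n_i})\in Q_0\times\Z$. Instruction (a) and the two cases of (b) then become the partial injections
$$(q,m)\mapsto(q',p_im),\qquad (q,p_im)\mapsto(q',p_jm),\qquad (q,m)\mapsto(q'',m)\ \text{ if } p_i\nmid m,$$
where $m$ ranges over $\Z$. Each has disjoint domain and image. So it extends to an involution of $Q_0\times\Z$ that exchanges the two and fixes everything else. Call these involutions $\iota_j$, indexed by $j$ in a finite cyclic group $\Z/\ell$. Each $\iota_j$ either fixes a given vertex of $\T$ or takes it to a neighbour, and each edge of $\T$ arises from exactly one $j$.

The hand--on--the--wall rule is the permutation
\begin{equation}\label{tour}
(j,c)\ \mapsto\ (j+1,\iota_j(c))
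\end{equation}
of $\Z/\ell\times Q_0\times\Z$. Suppose $z\in\T$ has successor $\iota_j(z)$. We claim that, starting from $(j+1,z)$, this rule runs through exactly the pairs $(i,c)$ with $c$ an ancestor of $z$, once each, and finishes at $(j,z)$.

We induct on the number of ancestors. Suppose we are at $(i,z)$ with $i\ne j$. If $\iota_i(z)=z$, we move to $(i+1,z)$. Otherwise $z'=\iota_i(z)$ has successor $z$. We then move to $(i+1,z')$, tour the ancestors of $z'$ by induction, reach $(i,z')$, and move to $(i+1,z)$. Each $z'$ with successor $z$ occurs for exactly one $i$, so the claim follows. Consequently $\Z/\ell\times\T$ is a single infinite orbit, and the pairs over the ancestors of any $z$ form an interval in it.

Put $\lambda=2\cdot7^B$ and $Q=(\Z/\ell\times Q_0)\sqcup\{+,-,\circ\}$. Extend \eqref{tour} to a permutation of $Q\times\Z$ by
\begin{gather*}
(\circ,m)\mapsto(\circ,m+1),\qquad (+,m)\mapsto(+,\lambda m),\\
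(-,\lambda m)\mapsto(-,m),\qquad (-,m)\mapsto(+,m)\ \text{ if }\lambda\nmid m.
\end{gather*}
Number the elements of $Q$ by $0,\ldots,|Q|-1$ and identify $(q,m)$ with the integer $|Q|m+q$. We obtain a Collatz--like permutation $\pi$ that does not depend on $e$ and has a branch of slope $\lambda\ge2$.

Let $\mu=3^e7^{B(e+1)}$, and take the walks with $a_0=(0,z_0)$, $b_0=(+,\mu)$ and $c_0=(\circ,0)$. They are disjoint. As $\mu$ is odd, $b_i=(+,\lambda^i\mu)$ and $b_{-i-1}=(-,\lambda^i\mu)$ for $i\ge0$. This gives (i).

The contents of the boxes in $I_w$ are coded by $\lambda^w\mu$. So if $a_i=(0,I_w)$, then $|a_i-b_w|<|Q|$. The walk from $a_0$ to $a_i$ projects to a path in $\T$ from $z_0$ to $I_w$, which must cover the geodesic. Thus (ii) follows from Lemma~\ref{tree}(i).

If $|a_i|\le2^n$, then $a_i$ lies over a configuration $c$ of size at most $n$. Let $z$ be the configuration on the spine supplied by Lemma~\ref{tree}(ii). Both $c$ and $z_0$ are ancestors of $z$. So the whole walk between $a_0$ and $a_i$ lies over ancestors of $z$, and these are no larger than $z$. This gives (iii).
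\end{proof}

\section{Freeness of the subgroups $J_1$ and $J_2$}\label{freeness section}

\begin{defn}
An \emph{arena} is a group $W=L*_{\langle\sigma\rangle}M$ of the following form.
\begin{itemize}
\item $P$ is a finitely presented group with elements $x$ and $y$. For all positive integers $\alpha$ and $\beta$ there is a homomorphism $\psi_{\alpha,\beta}:P\to\Z$, with $x\mapsto\alpha$ and $y\mapsto\beta$, whose kernel is free of finite rank.
\item $L$ is the HNN extension $\langle P,\sigma\mid\sigma^{-1}x\sigma=y\rangle$.
\item $M=N\rtimes\langle\sigma\rangle$, where $N$ is free of finite rank and has a $\sigma$--invariant subgroup $N_0$ of index two.
\end{itemize}
The arena is \emph{polynomial} when each $\ker\psi_{\alpha,\beta}$ in $P$, and $N$ in $M$, is at most polynomially distorted.
\end{defn}

The example to keep in mind has $P=\langle x,y\rangle\cong\Z^2$ and $M\cong\Z^2$. Then $L\cong G_2$, and $W$ is a subgroup of $G_3$. In any arena, comparing $\psi_{1,1}$ with $\psi_{1,2}$ shows that $\langle x\rangle\cap\langle y\rangle=1$.

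We will use the following standard fact several times.

\begin{lemma}\label{free}
Let $\Gamma$ be an amalgam or HNN extension over an infinite cyclic group $Z$. Suppose that $\Gamma$ acts on a set, that $Z$ acts freely with finitely many orbits, and that the point stabilisers in the vertex groups are free of finite rank. Then the point stabilisers in $\Gamma$ are free of finite rank.

In particular, if a homomorphism $\Gamma\to\Z$ is non--zero on $Z$ and has finite--rank free kernel on each vertex group, then its kernel is free of finite rank.
\end{lemma}

\begin{proof}
The action defines a cover of a graph of spaces for $\Gamma$ whose edge space is a circle. This cover is a finite graph of spaces. Its edge spaces are lines, and its vertex spaces have finite--rank free fundamental groups. Apply van Kampen's theorem.
\end{proof}

Until the end of Section~\ref{upper section}, fix an arena $W$, a linear--space family, and $e\in\N$. Put
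$$f_1(n)\ :=\ 2^{g_e^*(n)},\qquad f_2(n)\ :=\ 2^{g_e^*(2^n)}.$$
We will construct subgroups $J_1$ and $J_2$ whose distortion is governed by $f_1$ and $f_2$. The letter $C$ denotes constants that depend only on the fixed data and may change from line to line.

We may assume that $g_e$ is defined at every odd number. Indeed, $\tilde g_e(2w)=g_e(w)$ and $\tilde g_e(2w+1)=0$ define a linear--space family with $\tilde g_e^*(n)\le g_e^*(n)\le\tilde g_e^*(2n)$, and this change does not affect Propositions~\ref{lower} and~\ref{upper}. Take $\pi$ and the three walks from Proposition~\ref{labyrinth}.

Let $D$ be a positive common multiple of all the $\alpha_j$ and $\beta_j$ in \eqref{collatz}. On $\Omega:=\Z\times\{0,1,2\}$, let $\sigma$ and the elements $u\in P$ act on the right by
\begin{align*}
(m,0)\sigma&=(m,1), & (m,0)u&=(m+\psi_{1,D}(u),\,0),\\
(m,1)\sigma&=(m,2), & (m,1)u&=(m+\psi_{D,1}(u),\,1),\\
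(m,2)\sigma&=(\pi(m),0), & (m,2)u&=(m+\alpha_j\psi_{D/\beta_j,\,D/\alpha_j}(u),\,2)\quad\text{for } m\in m_j+\alpha_j\Z.
\end{align*}
Both $x\sigma$ and $\sigma y$ send $(m,0)$, $(m,1)$, $(m,2)$ to $(m+1,1)$, $(m+D,2)$, $(\pi(m)+D,0)$, respectively. So we have an action of $L$. It is transitive, because on $\Z\times\{0\}$ the element $x$ adds one. Moreover $\sigma^3$ acts there as $\pi$.

Let $\omega_0=(a_0,0)$ and let $K$ be its stabiliser in $L$. As $\langle x\rangle$ acts freely with finitely many orbits, $K$ is free of finite rank by Lemma~\ref{free}. By transitivity its rank does not depend on $e$. Define the \emph{height} of $\omega=(m,l)$ to be $\|\omega\|=|m|+2$. Each element of $L$ changes heights by at most a bounded factor.

Generate $W$ by $\sigma$, a finite generating set of $P$ that includes $x$ and $y$, and a basis of $N$. Take presentation complexes $X_L$ and $X_M$ on these generators that meet in the circle labelled $\sigma$. Their union has fundamental group $W$. Let $Y_0$ be the cover of $X_L$ with vertex set $\Omega$, and let $Y_0'$ be a second copy of it, with vertex set $\Omega'$. Each walk gives a line of $\sigma$--edges in each copy. Define two complexes.
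\begin{itemize}
\item The cover of $X_M$ corresponding to $N$ has a single line of $\sigma$--edges. Glue this to the $\sigma$--line through $\omega_0$ in $Y_0$. The result is $Y_1$.
\item The cover of $X_M$ corresponding to $N_0$ has vertex set $M/N_0=\Z\times\Z/2$, with $\sigma$ acting as $(1,0)$, and so has two $\sigma$--lines. Glue the first to the $\sigma$--line through $(b_0,0)$ in $Y_1$, and the second to the $\sigma$--line through $(c_0,0)'$ in $Y_0'$, matching these two vertices with $(0,0)$ and $(0,1)$. The result is $Y_2$.
\end{itemize}
Every edge labelled by a generator of $N$ is either a loop or a \emph{bridge} joining $(b_i,l)$ to $(c_i,l)'$. There is a bridge for every $i$ and $l$. Since we glue along lines,
$$\pi_1(Y_1,\omega_0)\ =\ K*N,\qquad \pi_1(Y_2,\omega_0)\ \cong\ K*N*N_0*K.$$
Let $J_1$ and $J_2$ be the images of these groups in $W$.

\begin{prop}\label{lifting}
For $\epsilon=1,2$, the map $\pi_1(Y_\epsilon,\omega_0)\to W$ is injective. So $J_\epsilon$ is free, of finite rank independent of $e$. Moreover, every geodesic word in $W$ that represents an element of $J_\epsilon$ labels a loop in $Y_\epsilon$ at $\omega_0$.
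\end{prop}

\begin{proof}
Let $\Xi$ be the set of vertices on the lines along which we glued. It is $\sigma$--invariant. A word on the generators of $L$ can be read from any vertex, and a word on the generators of $M$ from any vertex of $\Xi$. In both cases the endpoint and the homotopy class of the path depend only on the starting vertex and the group element.

Write the label of a loop at $\omega_0$ as $u_0v_1u_1\cdots v_ku_k$, where the $u_i$ are words in $L$ and the $v_i$ are words in $M$. Suppose some $v_i$, or some $u_i$ with $0<i<k$, represents a power of $\sigma$. Then we can homotope that subpath into a $\sigma$--line and merge it with its neighbours, reducing $k$. So we may assume the product is reduced in $L*_{\langle\sigma\rangle}M$. If it represents $1$, then $k=0$ and the loop is null--homotopic in $Y_0$. This proves injectivity.

Now take a geodesic word for the element the loop represents, and factor it in the same way with as few factors as possible. Deleting all letters other than $\sigma^{\pm1}$ defines a retraction $W\to\langle\sigma\rangle$. So a subword of a geodesic that represents a power of $\sigma$ contains no other letters, and our second factorisation is reduced too. By the normal form theorem, the two factorisations have the same length, and corresponding partial products differ on the right by powers of $\sigma$.

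Since $\Xi$ is $\sigma$--invariant, it follows by induction that each partial product of the geodesic word can be read from $\omega_0$, and that its endpoint differs from the corresponding vertex of the loop by the same power of $\sigma$. The last of these powers is trivial.
\end{proof}

\section{A lower bound on the distortion of $J_1$ and $J_2$ in $W$}\label{lower section}

Suppose $g_e(w)$ is defined, and take $i$ as in Proposition~\ref{labyrinth}(ii). There are two routes from $\omega_0$ to $(a_i,0)$. Theseus follows $\sigma^{3i}$, whereas the short cut is
$$u\ :=\ x^{b_0-a_0}\,\sigma^{3w}\,x^{a_i-b_w},$$
of length at most $3w+C$. So $\kappa:=\sigma^{3i}u^{-1}$ lies in $K$.

\begin{lemma}\label{peak}
$\pk(i)\le C(|\kappa|_K+1)$.
\end{lemma}

\begin{proof}
The walks are disjoint, so $a_i\neq b_w$ and $x^{b_w-a_i}\notin\langle y\rangle$. Therefore
$$\kappa\ =\ \sigma^{3i}\,x^{b_w-a_i}\,\sigma^{-3w}\,x^{a_0-b_0}$$
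is reduced in the HNN extension $L$. In the Bass--Serre tree, the geodesic from $P$ to $\kappa P$ thus crosses the edge $\sigma^j\langle x\rangle$, which joins $\sigma^jP$ to $\sigma^{j+1}P$, whenever $\min(0,3i)\le j<\max(0,3i)$. For each such $j$, every word on the generators of $L$ that represents $\kappa$ has a prefix representing an element $\sigma^jx^l$.

Apply this to the word obtained by spelling out a shortest expression for $\kappa$ in the generators of $K$. Its length is at most $C|\kappa|_K$. The path it labels from $\omega_0$ is a concatenation of loops from a fixed finite list, so $\|\omega_0\sigma^jx^l\|\le C$. The homomorphism $L\to\Z$ that extends $\psi_{1,1}$ and kills $\sigma$ shows that $|l|\le C|\kappa|_K$. As $x$ changes heights by a bounded amount, $\|\omega_0\sigma^j\|\le C(|\kappa|_K+1)$.

As $\sigma$ changes heights by a bounded factor, the same bound holds for $j=\max(0,3i)$. Since $\omega_0\sigma^{3j}=(a_j,0)$, the lemma follows.
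\end{proof}

\begin{prop}\label{lower}
For $\epsilon=1,2$ and all $n$, we have $f_\epsilon(n)\le C\Dist^W_{J_\epsilon}(Cn+C)$.
\end{prop}

\begin{proof}
Keep the notation above and let $z$ be a basis element of $N$. The element
$$h\ :=\ uzu^{-1}\ =\ \kappa^{-1}\,(\sigma^{3i}z\sigma^{-3i})\,\kappa$$
has length at most $6w+C$ in $W$. The expression on the right is in normal form in $J_1=K*N$. So, using the union of generating sets of $K$ and $N$, we have $|h|_{J_1}\ge2|\kappa|_K+1$. By Lemma~\ref{peak},
\begin{equation}\label{long}
2^{w+g_e(w)}\ \le\ C|h|_{J_1}.
\end{equation}
As $g_e$ is defined at odd numbers, for every $m$ there is a $w\le m+1$ with $w+g_e(w)\ge g_e^*(m)$. Taking $m=n$ settles the case $\epsilon=1$.

In $Y_2$ there is a much better short cut. Choose $j$ with $\beta_j\ge2\alpha_j$. From a vertex $(m,0)'$, apply a bounded power of $x$ to move into $m_j'+\beta_j\Z$, and then apply $\sigma^{-3}$. This replaces $|m|$ by at most $|m|/2+C$. So, by Proposition~\ref{labyrinth}(i), a path in $Y_0'$ of length at most $C\log(w+2)$ joins $(c_0,0)'$ to $(c_w,0)'$. Adding a bridge at each end gives a path from $(b_0,0)$ to $(b_w,0)$. Substitute its label for the subword $\sigma^{3w}$ of $u$ to get a word $\hat u$. Then $\hat h:=\hat uz\hat u^{-1}$ lies in $J_2$ and has length at most $C\log(w+2)$ in $W$.

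The subcomplex added to $Y_1$ to form $Y_2$ meets $Y_1$ in a line, and retracts onto that line because the line is contractible. This gives a retraction $J_2\to J_1$, which sends $\hat h$ to $h$. So $|h|_{J_1}\le C|\hat h|_{J_2}$. Now use \eqref{long}, choosing $w$ as above for $m=2^n$.
\end{proof}

\section{An upper bound on the distortion of $J_1$ and $J_2$ in $W$}\label{upper section}

Let $\Delta(n)\geq n$ be a non--decreasing function that bounds the distortion in $P$ of the finitely many kernels $\ker\psi_{\alpha,\beta}$ we have used, and the distortion of $N$ and $N_0$ in $M$. These are finitely generated normal subgroups with virtually cyclic quotient, so we may take $\Delta$ to be exponential. If $W$ is polynomial, we may take it to be a polynomial.

Fix $\epsilon\in\{1,2\}$. The vertices of $Y_\epsilon$ fall into finitely many $\langle x\rangle$--orbits. Choose a representative $\bar\omega$ of each, and an edge--path from $\omega_0$ to it. For $\omega=\bar\omega x^l$, let $\gamma_\omega$ be that path followed by $x^l$. Note that $|l|\le C\|\omega\|$. Define the \emph{cost} of an edge--path $\eta$ from $\omega$ to $\omega'$ to be the length in $J_\epsilon$ of the element represented by $\gamma_\omega\,\eta\,\gamma_{\omega'}^{-1}$. Cost is invariant under homotopy rel endpoints and is subadditive under concatenation.

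\begin{lemma}\label{cost}
\mbox{}
\begin{enumerate}
\item An edge labelled by a generator of $L$, whose endpoints have height at most $p$, costs at most $C\Delta(Cp)$.
\item An edge labelled by a generator of $N$ runs from $\xi\sigma^j$ to $\xi'\sigma^j$ for some $j\in\Z$ and some $\xi,\xi'\in\{(a_0,0),(b_0,0),(c_0,0)'\}$. Suppose all vertices on the paths labelled $\sigma^j$ from $\xi$ and from $\xi'$ have height at most $p$. Then the edge costs at most $Cp\,\Delta(Cp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with an observation. Consider paths of length at most $n$ between two fixed vertices, labelled entirely in $P$ or entirely in $M$. Closing such a path up by a fixed path of the same kind gives an element of some $\ker\psi_{\alpha,\beta}$, or of $N$ or $N_0$. Its length in that subgroup is at most $\Delta(n+C)$. So the path costs at most $C\Delta(n+C)$.

For (i), let the edge have label $s$ and run from $\bar\omega x^l$ to $\bar\omega'x^{l'}$. It costs the same as the path labelled $x^lsx^{-l'}$ from $\bar\omega$ to $\bar\omega'$, and $|l|,|l'|\le Cp$. If $s\in P$, the observation applies directly. If $s=\sigma$, this path is homotopic to the one labelled $\sigma y^lx^{-l'}$. Its first edge comes from a finite list, and the observation applies to the rest.

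For (ii), the vertices $\xi,\xi\sigma^{\pm1},\ldots,\xi\sigma^j$ are distinct, so $|j|\le Cp$. If the edge has label $s$, then it is homotopic to the path labelled $\sigma^{-j}\,(\sigma^js\sigma^{-j})\,\sigma^j$. The middle portion runs from $\xi$ to $\xi'$ and is covered by the observation. The other $2|j|$ edges are covered by (i).
\end{proof}

\begin{prop}\label{upper}
For $\epsilon=1,2$, we have $\Dist^W_{J_\epsilon}\sqsubseteq f_\epsilon$. If $W$ is polynomial, then $\Dist^W_{J_\epsilon}(n)\le f_\epsilon(Cn+C)^C$ for all $n$.
\end{prop}

\begin{proof}
Suppose $h\in J_\epsilon$ and $|h|_W\le n$. By Proposition~\ref{lifting}, $h$ is represented by a loop at $\omega_0$ with at most $n$ edges. We claim that Lemma~\ref{cost} applies to all these edges with $p=f_\epsilon(Cn+C)^C$.

In $Y_1$ every edge changes height by a bounded factor. So the vertices of the loop have height at most $2^{Cn+C}$, and the claim follows from Proposition~\ref{labyrinth}(iii).

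In $Y_2$, consider the function that is $\log\log\|\omega\|$ on $\Omega$ and $\log\|\omega\|$ on $\Omega'$. It changes by a bounded amount along every edge; for bridges this is Proposition~\ref{labyrinth}(i). So the loop has height at most $2^{2^{Cn+C}}$ in $\Omega$ and at most $2^{Cn+C}$ in $\Omega'$. If it visits $(b_i,l)$ or $(c_i,l)'$, then $|i|\le2^{Cn+C}$. Hence the segments of these two lines that occur in Lemma~\ref{cost}(ii) have height at most $2^{2^{Cn+C}}\le p$. For the line through $\omega_0$ we again use Proposition~\ref{labyrinth}(iii). This proves the claim.

Summing the costs gives $|h|_{J_\epsilon}\le Cnp\,\Delta(Cp)+C$. As $n\le p$, both assertions follow.
\end{proof}

\section{Arenas in free--by--cyclic groups}\label{embedding section}

For $G=F\rtimes\Z$, let $\chi:G\to\Z$ be the projection. We will use Mutanguha's result \cite[Lemma~4.1]{Mutanguha} that free--by--cyclic subgroups of $G$ are undistorted. In particular, $W\le G$ is undistorted when $\chi(W)\neq0$ and $W\cap F$ is non--trivial and finitely generated.

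\begin{lemma}\label{hyperbolic arena}
The group $\Ghyp$ is hyperbolic, free--by--cyclic, one--relator, $\textup{CAT}(0)$ and biautomatic, and has the rapid decay property. It contains an undistorted arena.
\end{lemma}

\begin{proof}
Eliminating $y$ and $\sigma$ from \eqref{hyperbolic} leaves one relation. Let $P=\langle x,y\mid U=V\rangle$ and $L=\langle P,\sigma\mid\sigma^{-1}x\sigma=y\rangle$.

The words $U$ and $V$ have the same exponent sums, so $x\mapsto\alpha$, $y\mapsto\beta$ defines a homomorphism $\psi_{\alpha,\beta}$ on $P$. For $\alpha,\beta>0$ it gives a circle--valued Morse function on the presentation complex, increasing along both sides $U$ and $V$ of the $2$--cell. The ascending and descending links are trees, because $U$ and $V$ begin with different letters and end with different letters. So the cover corresponding to $\ker\psi_{\alpha,\beta}$ is homotopy equivalent to a level set \cite{BB}, which is a finite graph. Thus $\ker\psi_{\alpha,\beta}$ is free of finite rank. (This is an instance of Brown's criterion \cite[\S4]{Brown}.) By Lemma~\ref{free}, applied twice, the map $\chi$ that sends $x,y,\sigma,\tau$ to $1$ exhibits $\Ghyp$ as free--by--cyclic.

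The cyclic word $UV^{-1}$ has length $180$, and its syllables have length at most $9$. No ordered pair of consecutive syllables occurs twice in it and its inverse. So it is not a proper power, and a piece meets at most three syllables and has length at most $27<180/6$. Thus $P$ is a $C'(1/6)$ group, and is torsion--free and hyperbolic.

An HNN extension of a torsion--free hyperbolic group along two maximal cyclic subgroups, whose conjugates meet each other trivially, is hyperbolic \cite{BF,KM}. Now $x,y$ is a basis of $H_1(P)$ and $x,\sigma$ is a basis of $H_1(L)$. So $L$, and then $\Ghyp$, is hyperbolic. Hyperbolic groups are biautomatic and have the rapid decay property \cite{Harpe}, and hyperbolic free--by--cyclic groups act geometrically on $\textup{CAT}(0)$ cube complexes \cite{HW}.

Let $M=\tau^{-1}P\tau$. It contains $\sigma$, and $M=N\rtimes\langle\sigma\rangle$ with $N=\tau^{-1}(\ker\psi_{1,1})\tau$. The elements of $\ker\psi_{1,1}$ with even exponent sum in $y$ provide $N_0$. The groups $L$ and $\tau^{-1}L\tau$ stabilise the two ends of an edge, with stabiliser $\langle\sigma\rangle$, in the Bass--Serre tree of $\Ghyp$. So $W:=\langle L,M\rangle$ is the arena $L*_{\langle\sigma\rangle}M$. By Lemma~\ref{free}, $W\cap\ker\chi$ is finitely generated, so $W$ is undistorted.
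\end{proof}

For polynomial groups we need two structure theorems.

\medskip
\noindent\textbf{Triangular representatives} \cite{BFH1,BFH2}. Every polynomially growing outer automorphism has a positive power represented by a homotopy equivalence $\Phi$ of a finite graph with edges $E_1,\ldots,E_m$, such that $\Phi$ fixes the vertices and $\Phi(E_i)=u_iE_iu_i'$ for closed paths $u_i,u_i'$ using only $E_1,\ldots,E_{i-1}$.

\medskip
\noindent\textbf{Linear growth} \cite{AM,DT}, in the form recorded in \cite[\S2.3]{Nguyen}. Suppose $G$ is polynomial of degree one and its monodromy is unipotent on $H_1(F)$. Then $G$ acts on a bipartite tree, preserving the colours black and white, so that the following hold.
\begin{itemize}
\item The stabiliser of a white vertex $v$ is $F_v\times\langle z_v\rangle$, where $F_v\le F$ is non--abelian and $\chi(z_v)=1$.
\item The stabiliser of a black vertex is isomorphic to $\Z^2$ and fixes the adjacent vertices $v$. It contains the corresponding $z_v$, and these are pairwise distinct.
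\item The stabilisers of two distinct black neighbours of a white vertex have cyclic intersection.
\end{itemize}
Note that $z_{gv}=gz_vg^{-1}$. In degree zero a unipotent monodromy is trivial as an outer automorphism, so $G=F\times\langle z\rangle$ with $\chi(z)=1$. In that case we take the tree to be a single white vertex $v$, with $z_v=z$.

\begin{lemma}\label{polynomial arena}
Every free--by--cyclic group $G$ that is polynomial of degree at least two contains an undistorted polynomial arena.
\end{lemma}

\begin{proof}
\emph{A splitting.} After passing to a subgroup of finite index, we may assume that the monodromy has a triangular representative $\Phi$. Consider the subgraph consisting of all the vertices and $E_1,\ldots,E_i$. On each of its components, $\Phi$ restricts to a homotopy equivalence that grows polynomially and is unipotent on homology. Take the least $i$ for which some component has degree at least two, and let $G'\le G$ be the fundamental group of the mapping torus of that component.

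Removing $E_i$ leaves one or two components. The fundamental groups $R_1$ and $R_2$ of their mapping tori have degree at most one; if there is one component, then $R_1=R_2$. The edge $E_i$ contributes an annulus to the mapping torus. So
$$G'\ =\ R_1*_{s_1=s_2}R_2\qquad\text{or}\qquad G'\ =\ \langle R_1,\tau\mid\tau^{-1}s_1\tau=s_2\rangle,$$
where $s_j\in R_j$ and $\chi(s_j)=1$. Let $T_j$ be the tree for $R_j$ described above.

\emph{Some $s_j$ acts hyperbolically on $T_j$.} For $s,s'\in\chi^{-1}(1)$, write $s\sim s'$ when $|s^{-n}s'^{\,n}|_F=O(n)$ as $n\to\infty$. This is an equivalence relation, it is invariant under conjugation, and commuting elements are equivalent. An element of $R_j\cap\chi^{-1}(1)$ that is elliptic on $T_j$ commutes with some $z_v$. Also $z_v$ commutes with $z_{v'}$ when $v$ and $v'$ are at distance two. So all such elements of $R_j$ are equivalent.

Suppose $s_1$ and $s_2$ were both elliptic. Then $R_1$, $R_2$ and, if present, $\tau$ would all preserve the class of $s_1$ under conjugation, and so $G'$ would too. We would have $|s_1^{-n}g^{-1}s_1^ng|_F=O(n)$ for every $g\in G'\cap F$, and $G'$ would have degree at most one. This is a contradiction. By symmetry we may assume $s:=s_1$ is hyperbolic.

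\emph{The group $M$.} Let $M=R_2$ in the amalgam case and $M=\tau R_1\tau^{-1}$ in the HNN case. Either way, $\langle R_1,M\rangle=R_1*_{\langle s\rangle}M$ and $M=N\rtimes\langle s\rangle$, where $N=M\cap F$. Here $N\neq1$. In the amalgam case this is because $G'\neq R_1$, and in the HNN case it is because $R_1$ has degree one. As $s$ acts unipotently on $H_1(N;\Z/2)$, it preserves a subgroup of index two. As $M$ is polynomial, $N$ is polynomially distorted in it.

\emph{The group $L$.} List the white vertices on the axis of $s$ in order as $(v_i)_{i\in\Z}$, so that $s^{-1}v_i=v_{i+\ell}$ with $\ell\ge1$. Let $o_i$ be the black vertex between $v_i$ and $v_{i+1}$, and put $z_i=z_{v_i}$. Then $[z_i,z_{i+1}]=1$ and $s^{-1}z_is=z_{i+\ell}$. Define
$$P\ :=\ \langle\,\zeta_0,\ldots,\zeta_\ell\ \mid\ [\zeta_i,\zeta_{i+1}]=1\ \ (0\le i<\ell)\,\rangle,\qquad x:=\zeta_0,\quad y:=\zeta_\ell.$$
Let $\psi_{\alpha,\beta}$ send $\zeta_0\mapsto\alpha$, $\zeta_\ell\mapsto\beta$, and the other generators to $1$. As $P$ is an iterated amalgam of copies of $\Z^2$ over the $\langle\zeta_i\rangle$, the kernel $S$ of $\psi_{\alpha,\beta}$ is free of finite rank by Lemma~\ref{free}.

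To bound the distortion of $S$, take positive powers $\eta_i$ of the $\zeta_i$ that all have the same image. Then
$$d_i\ :=\ \eta_i^{-n}\eta_0^n\ =\ (\eta_i^{-1}\eta_{i-1})^n\cdots(\eta_1^{-1}\eta_0)^n$$
has length $O(|n|)$ in $S$, and $\eta_0^{-n}\zeta_i\eta_0^n=d_i^{-1}\zeta_id_i$. So for fixed $g\in S$, the element $\eta_0^{-n}g\eta_0^n$ is $g$ times a fixed number of conjugates of the $d_i^{\pm1}$ by fixed elements. It therefore has length $O(|n|)$ in $S$. Hence $S$ is at most quadratically distorted in $S\rtimes\langle\eta_0\rangle$, which has finite index in $P$.

The group $L=\langle P,\sigma\mid\sigma^{-1}x\sigma=y\rangle$ is $\Lambda\rtimes\langle\sigma\rangle$, where
$$\Lambda\ =\ \langle\,\zeta_i\ (i\in\Z)\ \mid\ [\zeta_i,\zeta_{i+1}]=1\ (i\in\Z)\,\rangle\qquad\text{and}\qquad\sigma^{-1}\zeta_i\sigma=\zeta_{i+\ell}.$$
So $\zeta_i\mapsto z_i$ and $\sigma\mapsto s$ define a homomorphism $\theta:L\to R_1$.

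\emph{The map $\theta$ is injective.} Let $\Lambda_i=\langle\zeta_{i-1},\zeta_i,\zeta_{i+1}\rangle\cong F_2\times\Z$. The elements $z_{i-1}z_i^{-1}$ and $z_{i+1}z_i^{-1}$ of $F$ are non--trivial and fix $o_{i-1}$ and $o_i$, respectively. If they commuted, they would have a common non--trivial power, which together with $z_i$ would generate a $\Z^2$ fixing both $o_{i-1}$ and $o_i$. That is impossible. So they freely generate a free group, and $\theta$ is injective on $\Lambda_i$.

Now $\Lambda$ is the fundamental group of a line of groups, with vertex groups $\Lambda_i$ and edge groups $\langle\zeta_i,\zeta_{i+1}\rangle$. Its action on the Bass--Serre tree $T$ extends to $L$, with the same vertex stabilisers. There is a $\theta$--equivariant map $T\to T_1$ that sends the vertex $\Lambda_i$ to $v_i$ and the edge $\langle\zeta_i,\zeta_{i+1}\rangle$ to the path $v_io_iv_{i+1}$. The stabilisers of two distinct edges at the vertex $\Lambda_i$ generate a non--abelian subgroup of $\Lambda_i$. So the images of these edges cannot pass through the same black vertex. The map is therefore locally injective, and so injective. It follows that $\ker\theta$ acts trivially on $T$. So it lies in $\Lambda_0$ and is trivial.

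Thus $W:=\langle\theta(L),M\rangle\le R_1*_{\langle s\rangle}M$ is the polynomial arena $L*_{\langle\sigma\rangle}M$. Since $\chi\circ\theta$ restricts to $\psi_{1,1}$ on $P$, Lemma~\ref{free} shows that $W\cap F$ is finitely generated. So $W$ is undistorted.
\end{proof}

\section{Distortion functions, time functions and Dehn functions}\label{final section}

Let $G$ be as in Theorem~\ref{main}, and let $W\le G$ be the arena from Lemma~\ref{hyperbolic arena} or~\ref{polynomial arena}. As $W$ is undistorted, $\Dist^G_H\simeq\Dist^W_H$ for every finitely generated $H\le W$. The next result has no hypothesis on growth.

\begin{prop}\label{coarse}
There is an integer $r$ for which the four classes of functions named in Theorem~\ref{main}\textup{(i)--(iv)} coincide up to $\approx$.
\end{prop}

\begin{proof}
\emph{From \textup{(iv)} to \textup{(i)}.} Any Turing machine can be simulated step by step, with polynomial slowdown, by a one--tape machine with a fixed alphabet and binary input. This does not change its time function up to $\approx$. Number such machines by their binary descriptions, and number the binary strings in order of length. Define $g_e(w)=2^m$ when machine $e$ halts on string $w$ after exactly $m$ steps, and leave $g_e(w)$ undefined otherwise. To decide whether $g_e(w)=v$ one need only simulate $\log v$ steps, so this is a linear--space family.

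If $T$ is the time function of machine $e$, then
$$T(n)\ \le\ g_e^*(2^{n+1})\qquad\text{and}\qquad g_e^*(2^n)\ \le\ 2^{T(n+1)+n},$$
so $T\approx f_2$. By Propositions~\ref{lower} and~\ref{upper}, $f_2\approx\Dist^G_{J_2}$. By Proposition~\ref{lifting}, $J_2$ is free, and its rank $r$ does not depend on $e$.

\emph{From \textup{(i)} to \textup{(ii)}.} Computing normal forms in $F\rtimes\Z$ solves the word problem of $G$ in exponential time.

\emph{From \textup{(ii)} to \textup{(iv)}.} Let $H$ be the subgroup. Consider the machine that is given a word of length $n$ representing an element $h$ of the ambient group, lists the words on the generators of $H$ in order of length, and halts on finding one that equals $h$. It halts exactly when $h\in H$. It then takes at least $|h|_H$ and at most $\exp^{(C)}(|h|_H+n)$ steps. So its time function is $\approx$--equivalent to the distortion.

\emph{From \textup{(i)} to \textup{(iii)}.} Let $h_1,\ldots,h_r$ generate $H$, and let
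$$\Gamma\ =\ \langle\, G,p\ \mid\ [p,h_1]=\cdots=[p,h_r]=1\,\rangle.$$
For $h\in H$, every van Kampen diagram for $[h,p]$ has a $p$--corridor of length at least $|h|_H$. So $\Dist^G_H$ is $\preceq$ the Dehn function of $\Gamma$.

Conversely, take a word of length $n$ that represents $1$ and involves $p$. By Britton's lemma it has a subword $p^{\mp1}up^{\pm1}$, where $u$ is a word in $G$ representing an element of $H$. Convert $u$ to a word of length at most $\Dist^G_H(n)$ on the $h_i$, move $p^{\pm1}$ across it and cancel, and convert back to $u$. After at most $n$ such steps we have a word in $G$ of length at most $n$. As $G$ has at most quadratic Dehn function \cite{BG}, the total area is polynomial in $n+\Dist^G_H(n)$. So the Dehn function of $\Gamma$ is $\approx\Dist^G_H$.

\emph{From \textup{(iii)} to \textup{(iv)}.} Given a word of length $n$, search for a van Kampen diagram for it of area $m=0,1,2,\ldots$ in turn, halting when one is found. Stage $m$ takes at least one step and at most $\exp^{(C)}(m+n)$ steps. So the time function of this machine is $\approx$--equivalent to the Dehn function.
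\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $f$ is $\simeq$--equivalent to a function in one of the four classes, then by Proposition~\ref{coarse} it is $\approx$--equivalent to a function in each of the others. As $f$ is steep, Lemma~\ref{steep} improves $\approx$ to $\simeq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{low}]
Use the family with $g_e=g$ for all $e$, so that $f_1=2^g$. The arena is polynomial, so Propositions~\ref{lower} and~\ref{upper} give
$$2^{g(n)}\ \preceq\ \Dist^G_{J_1}(n)\ \preceq\ 2^{Cg(n)}.$$
Iterating the hypothesis on $g$ gives a constant $C'$ with $Cg(n)\le g(C'n+C')$. So the two bounds are $\simeq$--equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ackermann}]
For $k\ge3$ we have
$$2^{A_k(n)}\ \le\ A_{k-1}(A_k(n))\ =\ A_k(n+1),$$
so $A_k$ is steep. Consider the machine that, on an input of length $n$, evaluates $A_k(n)$ in unary by nested loops. By induction on $k$, it takes at least $A_k(n)$ steps and at most a polynomial in $A_k(n)$. By Lemma~\ref{steep} its time function is $\simeq A_k$, and Theorem~\ref{main} applies.

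The case $k=2$ is Theorem~\ref{low} with $g(n)=n$. For $k=1$ take the cyclic factor of $F\rtimes\Z$. Increase $r$, if necessary, to cover these two subgroups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dehn}]
Given a steep Dehn function $f$, or $f=A_k$ with $k\geq3$, take $H\le G_3$ from Theorem~\ref{main}. The group $\Gamma$ in the proof of Proposition~\ref{coarse} has a presentation of the stated form, and its Dehn function is $\approx f$. By Lemma~\ref{steep}, it is $\simeq f$.
\end{proof}

\end{document}
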